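\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\area}{\mathsf{area}}
\newcommand{\chain}{\mathsf{chain}}
\newcommand{\rot}{\mathsf{rot}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\eps}{\varepsilon}

\title{On the Scaling Limit of Fighting Fish and Tamari Intervals}
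\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fighting fish were proposed by Duchi, Guerrini, Rinaldi and Schaeffer as a model of random branching surfaces. We determine the scaling limit of this model. The boundary of a uniform fighting fish of size $n$, rescaled by $n^{3/4}$ horizontally and $n^{1/2}$ vertically, converges to a random closed curve. As a metric space, the fish converges to a real tree of Hausdorff dimension $4/3$. Its area divided by $n^{5/4}$ has a limit law whose moments are, up to explicit factors, the perturbation coefficients of the ground state energy of the cubic oscillator. The same limits describe the two Dyck paths and the longest chain of a uniform Tamari interval, which proves in particular a conjecture of Chapuy.
\end{abstract}

\maketitle

\section{Introduction}

Duchi, Guerrini, Rinaldi and Schaeffer \cite{DGRS-A} defined fighting fish by allowing directed convex polyominoes to branch out of the plane. They proved that the number of fighting fish of size $n$ is
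\begin{equation}\label{eqn:count}
\frac{2}{(n+1)(2n+1)}\binom{3n}{n}\sim\frac{\sqrt3}{2\sqrt\pi}\,n^{-5/2}\Big(\frac{27}{4}\Big)^n,
\end{equation}
and that the average area has order $n^{5/4}$. The area of a parallelogram polyomino has order $n^{3/2}$ and follows the Airy law in the limit (see \cite{Richard}), so they suggested that fighting fish belong to a new universality class. The purpose of this paper is to find the limit shape and the area law of that class.

Much of the later work is bijective. Fang \cite{Fang} related fighting fish to two-stack-sortable permutations. Duchi and Henriet related them to non-separable planar maps \cite{DH-A} and to Tamari intervals \cite{DH-B}, where the area corresponds to the length of a longest chain. Eu, Fu and Pan \cite{EFP} encoded a fish by a tree on its stem cells and obtained a direct bijection with left ternary trees.

On the probabilistic side, Chapuy \cite{Chapuy} found the limit law of the height of one random point on either path of a uniform Tamari interval. Bertoin, Curien and Riera \cite{BCR} developed the theory of self-similar Markov trees. They suggested that it describes the labeled trees of Boltzmann fighting fish started from a large label, and an application to the upper path of a Tamari interval is anticipated in \cite{Chapuy}. Contat and Curien \cite{CC} proved convergence to such a tree for fully parked trees of bounded degree, under Boltzmann laws in which the root label tends to infinity and the size is random. To our knowledge, no scaling limit has been proved for uniform fighting fish or Tamari intervals of a given size, and the limit law of the area has not been found.

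\subsection{Fighting fish}
A \emph{cell} is a square standing on a corner, so that it has an upper and a lower edge on its left and on its right. An edge that is not glued to another cell is \emph{free}. A \emph{fighting fish} grows from one cell, the \emph{head}, by finitely many operations of the following kinds.
\begin{enumerate}[label=(A\arabic*)]
\item Glue the left lower edge of a new cell to a free right upper edge.
\item Glue the left upper edge of a new cell to a free right lower edge.
\item Let $a$ and $b$ be glued to the right upper and right lower edge of a common cell, respectively. If the right lower edge of $a$ and the right upper edge of $b$ are free, glue a new cell to both of them.
\end{enumerate}
A fish has \emph{size} $n$ if it has $2n+2$ free edges. Let $\F_n$ be the set of these fish. Let $\area(F)$ be the number of cells of $F$, and let $d_F$ be the graph distance on its cells, two cells being adjacent when they are glued together.

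We project a fish to the plane so that its edges are the vectors $(\pm1,\pm\frac12)$ and the left point of its head is the origin. Read counterclockwise from the origin, the free edges form a closed polygonal curve, the \emph{boundary} of the fish.

\subsection{Tamari intervals}
A Dyck path of size $n$ is a word with $n$ up steps $\mathsf U$ and $n$ down steps $\mathsf D$ that stays at nonnegative height. We also view it as a function on $[0,2n]$. It is \emph{prime} if it is nonempty and returns to height $0$ only at its end. The Tamari order is generated by the moves that replace a factor $\mathsf DB$, with $B$ a prime Dyck path, by $B\mathsf D$. An \emph{interval} is a pair $[P,Q]$ with $P\le Q$. Let $\chain(P,Q)$ be the largest number of moves in a chain from $P$ to $Q$. Chapoton \cite{Chapoton} proved that there are $\frac{2}{n(n+1)}\binom{4n+1}{n-1}$ intervals of size $n$.

\subsection{Main results}
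Let $F_n$ be uniform in $\F_n$, and let $(x_n(t),y_n(t))_{0\le t\le1}$ be its boundary, traversed at constant speed. In Section \ref{sec:blocks}, we encode a fish by a plane tree whose contour is this curve. In Sections \ref{sec:corner}--\ref{sec:limit}, we prove an invariance principle for such trees, which gives the following result.

\begin{thm}\label{thm:curve}
There is a random closed curve $(\bH,\bY):[0,1]\to\RR^2$ such that
\[
(n^{-3/4}x_n,\ n^{-1/2}y_n)\longrightarrow(\bH,\bY)
\]
in distribution for the uniform topology. Almost surely, $\bH$ is H\"older continuous of every order less than $3/4$, and $\bY$ of every order less than $1/2$.
\end{thm}

The law of the curve is built in Section \ref{sec:limit} from the L\'evy measure
\begin{equation}\label{eqn:Pi}
\Pi(dx\,dm)=\frac{1}{\pi\sqrt3}\,x^{1/2}m^{-5/2}e^{-4x^2/(3m)}\,dx\,dm,\qquad x,m>0.
\end{equation}
Let $\T$ be the real tree coded by $\bH$, that is, the quotient of $[0,1]$ by the pseudo-distance $d_{\bH}(t,t')=\bH(t)+\bH(t')-2\min_{[t,t']}\bH$.

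\begin{thm}\label{thm:metric}
Jointly with Theorem \ref{thm:curve}, the metric space $(F_n,n^{-3/4}d_{F_n})$ converges in distribution to $\T$ for the Gromov--Hausdorff topology. Almost surely, $\T$ has Hausdorff dimension $4/3$.
\end{thm}

Since $\frac34+\frac12>1$, the Young integral $\bA=\int_0^1\bH\,d\bY$ exists. To describe its law, set $w_0(x)=x\sqrt{1+x}$. For $k\ge1$, there are a unique number $e_k$ and a unique analytic function $w_k$ on $|x|<1$ such that
\begin{equation}\label{eqn:recursion}
2w_0w_k+e_k=w_{k-1}'-\sum_{i=1}^{k-1}w_iw_{k-i}.
\end{equation}
The first values are $e_1=1$, $e_2=-11/16$ and $e_3=-465/256$. The recursion says that $\psi=\exp(-\sum_{k\ge0}\lambda^{k-1}\int w_k)$ formally solves
\[
-\lambda^2\psi''+(x^2+x^3)\psi=\Big(\sum_{k\ge1}e_k\lambda^k\Big)\psi .
\]
Thus the $e_k$ are the perturbation coefficients of the ground state energy of the cubic oscillator, studied in another normalization by Bender and Dunne \cite{BD}. In Section \ref{sec:area}, we obtain the counterpart of the Airy law for fighting fish.

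\begin{thm}\label{thm:area}
Jointly with Theorem \ref{thm:curve}, $n^{-5/4}\area(F_n)$ converges to $\bA$ in distribution and with all moments. The law of $\bA$ is determined by its moments, which are
\begin{equation}\label{eqn:moments}
\EE[\bA^k]=-\frac{18\sqrt\pi\;k!\;e_k}{972^{k/4}\,\Gamma\big(\frac{5k}{4}-\frac32\big)},\qquad k\ge1.
\end{equation}
\end{thm}

For instance, $\EE[\bA]\approx1.1657$ and $\EE[\bA^2]=11\sqrt\pi/(8\sqrt3)\approx1.4071$. In Section \ref{sec:tamari}, we apply the invariance principle to Tamari intervals.

\begin{thm}\label{thm:tamari}
Let $[P_n,Q_n]$ be a uniform Tamari interval of size $n$. Then
\[
\Big(\frac{P_n(2n\,\cdot)}{n^{3/4}},\ \frac{Q_n(2n\,\cdot)}{n^{3/4}},\ \frac{\chain(P_n,Q_n)}{n^{5/4}}\Big)
\longrightarrow\Big(\frac{2^{-3/4}}{3}\bH,\ 2^{-3/4}\bH,\ 2^{3/4}\bA\Big)
\]
in distribution in $C[0,1]^2\times\RR$.
\end{thm}

Chapuy conjectured that the lower path is asymptotically one third of the upper path at a uniform abscissa \cite[Eq.~(5)]{Chapuy}, and proved the analogous statement for the up steps of a uniform rank. Since his limit law for the height has no atom at $0$, Theorem \ref{thm:tamari} implies the conjecture.

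\section{A tree structure on the blocks of fighting fish}\label{sec:blocks}

In this section, we encode fighting fish by plane trees and enumerate these trees. The encoding refines the decomposition into vertical slices of \cite{DGRS-A} (see also the labeled tree in \cite[Chapter 8]{BCR}). The trees are a variant of the fully parked trees of \cite{Chen,CC}.

\subsection{Positive trees}
\begin{defi}
Let $T$ be a plane tree in which each node $v$ carries a pair $\xi(v)=(\xi^-(v),\xi^+(v))\in(\frac12\mathbb Z)^2$ with integer sum $\eta(v)$. The \emph{label} $\ell(v)$ is the sum of $\eta$ over $v$ and its descendants. We call $T$ a \emph{positive tree} if all labels are at least $1$. Let $|T|$ be its number of nodes, let $\ell(T)$ be the label of its root, and let $\area(T)=\sum_v\ell(v)$.
\end{defi}

A \emph{forest} $f$ is a finite, possibly empty, sequence of positive trees. We define $|f|$ and $\ell(f)$ by summing over its trees. Traverse a tree or a forest $f$ in depth-first order, making a step $(1,\xi^-(v))$ on entering a node $v$ and a step $(-1,\xi^+(v))$ on leaving it. The resulting piecewise linear path $(H(t),Y(t))_{0\le t\le2|f|}$, from $(0,0)$ to $(0,\ell(f))$, is the \emph{contour} of $f$.

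Let $d(v)$ be the height of $v$, the root having height $1$. Then $\area(T)=\sum_vd(v)\eta(v)$. The mean of $H$ on each of the two steps of $v$ is $d(v)-\frac12$, so
\begin{equation}\label{eqn:green}
\area(T)=\int H\,dY+\tfrac12\ell(T).
\end{equation}

A \emph{fish tree} is a positive tree in which all $\xi^\pm(v)$ belong to $\{-\frac12,\frac12\}$.

\begin{pro}\label{pro:blocks}
There is a bijection $F\mapsto T$ from $\F_n$ onto the fish trees with $|T|=n$ and $\ell(T)=1$, with the following properties.
\begin{enumerate}
\item The boundary of $F$ consists of a step $(1,-\frac12)$, the contour of $T$, and a step $(-1,-\frac12)$.
\item We have $\area(F)=\area(T)$.
\item There is a surjection from the cells of $F$ to the nodes of $T$ which changes distances by at most $2\max_v\ell(v)$.
\end{enumerate}
\end{pro}

\begin{proof}
Say that a cell $a$ \emph{sits on} a cell $b$ if $a$ and $b$ are glued to the right upper and right lower edge of a common cell, respectively. This relation arranges the cells in maximal vertical chains, called \emph{columns}. The operation (A3) applies only to two consecutive cells of a column. Cut each column between the consecutive cells to which (A3) has not been applied, and call the pieces \emph{blocks}.

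Let $v$ be a block with $\ell(v)$ cells. All its right edges, except the lowest and the highest, are used by $\ell(v)-1$ operations (A3). Set $\xi^-(v)=\frac12$ if the lowest one is free, and $\xi^-(v)=-\frac12$ if it is used by (A2). Define $\xi^+(v)$ in the same way from the highest edge and (A1). The cells glued to the right of $v$ form a whole column, possibly empty, of $\ell(v)-\eta(v)$ cells. Declare the blocks of this column, from bottom to top, to be the children of $v$. Then $\ell(v)$ equals $\eta(v)$ plus the sum of $\ell$ over the children of $v$. Hence the blocks form a fish tree $T$, whose root is the head and has label $1$.

Conversely, take a fish tree with root label $1$ and start from the head. Once the cells of a block $v$ have been created, perform the $\ell(v)-1$ operations (A3) and the operations prescribed by $\xi(v)$. Then cut the new column according to the labels of the children of $v$. These operations are legal since different blocks use different edges. This inverts the construction.

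Apart from the two left edges of the head, the free edges come in pairs, one pair for each block $v$. The first is the lowest right edge of $v$ if it is free, and otherwise the left lower edge of the cell glued to it. Its direction is $(1,\xi^-(v))$. The second is defined symmetrically at the top and has direction $(-1,\xi^+(v))$. By induction, the boundary from the bottom point to the top point of $v$ is the contour of the subtree at $v$. This proves (i) and $|T|=n$. The assertion (ii) holds since the blocks partition the cells.

For (iii), send each cell to its block. Adjacent cells lie in adjacent blocks, so distances do not increase. On the other hand, every cell of a non-root block is glued to a cell of the parent block, and two cells of a block $v$ are at distance at most $2\ell(v)$. Joining two cells through the last common ancestor of their blocks gives the bound.
\end{proof}

\begin{exa}
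The fish of size $3$ formed by a $2\times2$ square has three blocks. They form a path with labels $1,2,1$, and the values of $\eta$ from the root on are $-1,1,1$.
\end{exa}

\subsection{Enumeration of fish trees}
Summing over all fish trees, define
\[
W(u)=\sum_Tz^{|T|}u^{\ell(T)}e^{\theta\,\area(T)}=\sum_{k\ge0}W_k(u)\theta^k,\qquad A=[u^1]W(u)=\sum_{k\ge0}A_k\theta^k .
\]
A fish tree consists of a root, whose decorations contribute $u+2+u^{-1}$, and a forest, subject to the root label being positive. Hence
\begin{equation}\label{eqn:functional}
W(ue^{-\theta})=\frac{z(1+u)^2}{u\,(1-W(u))}-z\,(u^{-1}+2+A).
\end{equation}
Put $z=s(1-s)^2$. The generating function of fighting fish is $A_0=s-s^3/(1-s)^2$ by \cite[Section 3.1]{DGRS-B}. At $\theta=0$, the equation (\ref{eqn:functional}) for $V=1-W_0$ becomes
\[
V^2-\big((1-s)(1+3s)+z/u\big)V+z(1+u)^2/u=0 .
\]
Its root without a pole at $u=0$ is
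\begin{equation}\label{eqn:V}
V=\frac{(1-s)(1+3s)}{2}+\frac{z}{2u}-J,\qquad J=\frac{(1-s)(s-u)}{2u}\sqrt{(1-s)^2-4su},
\end{equation}
and its other root is $V+2J$.

\begin{lem}\label{lem:enumeration}
For $1\le j\le m$, the number of fish trees with $m$ nodes and root label $j$ is
\[
\frac{8mj+m-3j}{(m+j)(2m+2j-1)(3m+j-2)}\binom{2j}{j}\binom{3m+j-2}{m-j}.
\]
\end{lem}

\begin{proof}
Let $c_j=\frac1{j+1}\binom{2j}j$. Expanding the square root in (\ref{eqn:V}) gives
\[
[u^j]W_0=c_{j-1}s^j(1-s)^{2-2j}-c_js^{j+2}(1-s)^{-2j}.
\]
By Lagrange inversion, $[z^m]s^i(1-s)^{-k}=\frac{2i+k}{3m+k-i}\binom{3m+k-i}{m-i}$. With $M=3m+j-2$, the required number is therefore $\frac1M\binom{2j}j\big(\binom M{m-j}-4\binom M{m-j-2}\big)$, which simplifies to the stated expression.
\end{proof}

\section{On positive trees with a marked corner}\label{sec:corner}

In this section, we state the invariance principle and relate marked trees to a random walk. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on the model and on exponents that have been fixed.

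\subsection{Critical models}
Fix $\omega\in(0,1)$ and a random decoration $\xi=(\xi^-,\xi^+)$ with all moments finite, whose sum $\eta$ takes each of the values $0$ and $1$ with positive probability. Give a positive tree the weight
\[
\nu(T)=\prod_{v\in T}\omega^2\,\PP(\xi=\xi(v)),
\]
and let $\nu(m,j)$ be the total weight of the positive trees with $m$ nodes and root label $j$. For measures on a Euclidean space whose first two coordinates are $(x,m)$, we write $\mu_n\Rightarrow\mu$ if their restrictions to $\{m>\eps\}$ converge weakly for every $\eps>0$.

\begin{defi}
These data form a \emph{critical model} with constants $a,b>0$ if the following conditions hold, where $a_n=an^{3/4}$ and $b_n=bn^{1/2}$.
\begin{enumerate}[label=(B\arabic*)]
\item We have $\sum_T\nu(T)=1-\omega$. The random forest $\ff$ with law $\PP(\ff=(T_1,\dots,T_k))=\omega\prod_i\nu(T_i)$ satisfies $\EE\,\ell(\ff)=-\EE\,\xi^-=-\EE\,\xi^+$.
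\item For all $m,j\ge1$, we have $\PP(|\ff|=m,\ \ell(\ff)=j)\le Cm^{-9/4}e^{-cj^2/m}$ and $\nu(m,1)\ge cm^{-5/2}$.
\item We have $a_n\PP\big((\ell(\ff)/b_n,|\ff|/n)\in\cdot\,\big)\Rightarrow\Pi$.
\end{enumerate}
\end{defi}

Take $\xi$ and $\ff$ independent, and let $(\xi,\ff)$ be the tree whose root has decoration $\xi$ and subtrees $\ff$. For every positive tree $T$,
\begin{equation}\label{eqn:root}
\nu(T)=\omega\,\PP\big((\xi,\ff)=T\big).
\end{equation}
Let $T_n$ be the random tree with law $\nu/\nu(n,1)$ on the positive trees with $n$ nodes and root label $1$. Rescale its contour by setting $H_n(t)=H(2nt)/a_n$ and $Y_n(t)=Y(2nt)/b_n$ for $0\le t\le1$.

\begin{thm}\label{thm:invariance}
In every critical model,
\[
\Big(H_n,\ Y_n,\ \frac{\area(T_n)}{a_nb_n}\Big)\longrightarrow\Big(\bH,\ \bY,\ \int_0^1\bH\,d\bY\Big)
\]
in distribution, and all moments of the third coordinate converge. The law of $(\bH,\bY)$ does not depend on the model, and it has the H\"older regularity stated in Theorem \ref{thm:curve}.
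\end{thm}

The proof is completed in Section \ref{sec:limit}. We first check that the theorem applies to fighting fish.

\begin{lem}\label{lem:fish-critical}
Let $\omega=\frac89$, and let $\xi^-,\xi^+$ be independent, each equal to $\frac12$ with probability $\frac14$ and to $-\frac12$ otherwise. This is a critical model with $a=b=1$, and $T_n$ is the tree of a uniform fish in $\F_n$.
\end{lem}

\begin{proof}
The weight of a fish tree is $\nu(T)=(4/27)^{|T|}3^{-\ell(T)}$, so $T_n$ is uniform. At $s=\frac13$, that is, $z=\frac4{27}$, the formula (\ref{eqn:V}) reads
\[
V(u)=\tfrac23+\tfrac{2}{27u}\big(1-(1-3u)^{3/2}\big).
\]
At $u=\frac13$ we have $V=\frac89$ and $\EE\,\ell(\ff)=-uV'/V=\frac14$. This is (B1). By Lemma \ref{lem:enumeration}, with $M=3m+j-2$,
\[
\nu(m,j)=\frac49\cdot\frac{8mj+m-3j}{(m+j)(2m+2j-1)M}\,4^{-j}\binom{2j}{j}\,\PP\big(\Bin(M,\tfrac13)=m-j\big).
\]
Here $M/3-(m-j)=(4j-2)/3$. The standard local estimates for the binomial law give $\nu(m,j)\le Cj^{1/2}m^{-5/2}e^{-cj^2/m}$ for all $m,j$, and
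\[
\nu(m,j)\sim\frac{\omega}{\pi\sqrt3}\,j^{1/2}m^{-5/2}e^{-4j^2/(3m)}
\]
uniformly for $j/\sqrt m$ in compact subsets of $(0,\infty)$. By (\ref{eqn:root}) with $\eta=0$, we have $\PP(|\ff|=m,\ell(\ff)=j)\le C\nu(m+1,j)$. Together with (\ref{eqn:count}), this proves (B2). Finally, adding a root changes the size and the label by at most $1$, and gives a positive tree whenever $\ell(\ff)\ge2$. So (\ref{eqn:root}) and the two estimates give (B3).
\end{proof}

\subsection{The spine of a corner}
A \emph{corner} of a nonempty tree or forest $f$ is an integer time $t$ with $0<t<2|f|$. At a corner $t$ of a positive tree $T$, the traversal is at a node $v_1$. Let $v_1,\dots,v_h$ be the path from $v_1$ to the root. Let $f_i^-$ (resp. $f_i^+$) be the forest of the subtrees of $v_i$ that are traversed entirely before (resp. after) time $t$. We call $X_i=(\xi_i,f_i^-,f_i^+)$, where $\xi_i=\xi(v_i)$, a \emph{vertebra}, and $(X_1,\dots,X_h)$ the \emph{spine} of $t$.

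For any sequence of vertebrae, set
\[
S_k^\pm=\sum_{i\le k}\big(\xi_i^\pm+\ell(f_i^\pm)\big),\qquad N_k^\pm=\sum_{i\le k}\big(\tfrac12+|f_i^\pm|\big),
\]
and put $S=S^-+S^+$ and $N=N^-+N^+$. In a spine, $S_k$ is the label of $v_k$ and $N_k$ is the size of its subtree. Moreover,
\begin{equation}\label{eqn:position}
(t,H(t),Y(t))=(2N_h^-,\,h,\,S_h^-).
\end{equation}
Thus the pairs $(T,t)$ are in bijection with the nonempty sequences of vertebrae such that $S_1,\dots,S_h\ge1$.

Under $\PP$, let $X_1,X_2,\dots$ be independent, each formed by independent copies of $\xi$, $\ff$ and $\ff$. The two forests of a vertebra supply the factor $\omega^2$ of its node, so
\begin{equation}\label{eqn:spine}
\PP\big((X_1,\dots,X_h)\text{ is the spine of }(T,t)\big)=\nu(T),\qquad h=H(t).
\end{equation}
A random walk along branches is also the main tool in \cite{CC}. We combine it with the cycle lemma \cite{Raney} in order to fix the size. If $S_h=1$, exactly one of the $h$ cyclic shifts of $(X_1,\dots,X_h)$ is a spine. It starts after the last minimum of $S$, and we denote it by $\rot(X_1,\dots,X_h)$. Let $\Sigma_n$ be the spine of a uniform corner of $T_n$. For every function $G\ge0$, we obtain
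\begin{equation}\label{eqn:cycle}
\EE\,G(\Sigma_n)=\frac{1}{(2n-1)\nu(n,1)}\sum_{h\ge1}\frac1h\,\EE\big[G(\rot(X_1,\dots,X_h));\ S_h=1,\ N_h=n\big].
\end{equation}
By (B2), the prefactor is at most $Cn^{3/2}$.

\subsection{Estimates for the walk}
For $m\ge1$ and $p\ge2$, the conditions (B2) and (B3) give
\begin{equation}\label{eqn:tails}
\begin{gathered}
cm^{-3/4}\le\PP(|\ff|>m)\le Cm^{-3/4},\qquad \EE[\,|\ff|;\,|\ff|\le m]\le Cm^{1/4},\\
\EE[\ell(\ff);\,|\ff|>m]\le Cm^{-1/4},\qquad \EE[\ell(\ff)^p;\,|\ff|\le m]\le Cm^{p/2-3/4}.
\end{gathered}
\end{equation}
Let $(\bS^-,\bN^-)$ and $(\bS^+,\bN^+)$ be independent L\'evy processes with L\'evy measure $\Pi$, where $\bS^\pm$ is the compensated sum of its jumps and $\bN^\pm$ is the sum of its jumps. Let $(\bS,\bN)$ be their sum. Then $\bS$ is a centered $\frac32$-stable process with no negative jumps, and $\bN$ is a $\frac34$-stable subordinator. Multiplying time by $c$ has the same effect in law as multiplying $\bS$ by $c^{2/3}$ and $\bN$ by $c^{4/3}$.

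\begin{lem}\label{lem:walk}
The following results hold under $\PP$.
\begin{enumerate}
\item The processes $(S^\pm_{\lfloor a_nr\rfloor}/b_n,\,N^\pm_{\lfloor a_nr\rfloor}/n)_{r\ge0}$ converge jointly in distribution to $(\bS^\pm,\bN^\pm)$ for the Skorokhod topology.
\item For $r>0$, the pair $(\bS_r,\bN_r)$ has a bounded continuous density $p_r$. If $h/a_n\to r$, then
\[
\sup_{j,m}\big|nb_n\PP(S_h=j,N_h=m)-p_r(j/b_n,m/n)\big|\to0 .
\]
\item We have $\PP(S_h=j,N_h=m)\le Ch^{-2}$ and $\PP(S_h=1,N_h=n)\le Chn^{-9/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By (B3), the times, labels and sizes of the forests of size more than $\eps n$ converge, on each side, to a Poisson process of intensity $dr\otimes\Pi$ on $\{m>\eps\}$. Consider the other forests and the decorations on a bounded time interval. By (\ref{eqn:tails}), their contribution to $N^\pm/n$ has mean $O(\eps^{1/4})$. Their contribution to $S^\pm/b_n$ is a drift plus a martingale of variance $O(\eps^{1/4})$. By (B1)--(B3), the slope of the drift tends to $-\int_{m>\eps}x\,d\Pi$. Apply Doob's inequality and let $\eps\to0$.

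(ii) We follow Gnedenko's argument. Let $\chi$ be the characteristic function of $(S_1,N_1)$. By (i), $|\chi(\alpha/b_n,\alpha'/n)|^{a_n}$ converges locally uniformly to
\[
\exp\Big(-2\int(1-\cos(\alpha x+\alpha'm))\,d\Pi\Big),
\]
which is less than $1$ off the origin. Using this on the compact set $1\le\alpha^2/b^2+|\alpha'|\le2$, we get
\begin{equation}\label{eqn:chi}
|\chi(\alpha,\alpha')|\le\exp\big(-c(\alpha^2+|\alpha'|)^{3/4}\big)
\end{equation}
near the origin. The support of $(S_1,N_1)$ contains $(0,1)$, $(1,1)$ and $(1,2)$. Hence $|\chi|<1$ elsewhere in $[-\pi,\pi]^2$, and (\ref{eqn:chi}) holds on this whole square. Fourier inversion and dominated convergence give (ii).

(iii) The first bound follows by integrating the $h$-th power of (\ref{eqn:chi}). For the second, note that $\PP(S_1=j,N_1=m)\le Cm^{-9/4}$, by (B2) applied to the larger of the two forests. Conditioning on the other vertebrae, we see that the event that some increment of $N$ exceeds $n/12$ contributes at most $Chn^{-9/4}$.

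Otherwise, in one of the two halves of the sequence, the increments of size at most $n/12$ add up to at least $n/2$. Their partial sums then advance by at least $n/12$ three times in succession. By the strong Markov property, Markov's inequality and (\ref{eqn:tails}), this has probability at most $C(hn^{-3/4})^3$. By the first bound, the other half contributes a factor $Ch^{-2}$. The result follows.
\end{proof}

By (\ref{eqn:cycle}) and Lemma \ref{lem:walk}(iii), the length $h$ of $\Sigma_n$ satisfies
\begin{equation}\label{eqn:height}
\PP\big(h\notin[\delta n^{3/4},\delta^{-1}n^{3/4}]\big)\le C\delta,\qquad0<\delta\le1.
\end{equation}

\section{On the regularity of the contour}\label{sec:holder}

In this section, we bound the increment of the contour between two corners in terms of their spines. Fix $\eps\in(0,\frac12)$.

The \emph{right word} of a sequence of vertebrae lists, for $i=1,2,\dots$, the trees of $f_i^+$ followed by the number $\xi_i^+$. The \emph{left word} lists the trees of $f_i^-$ in reverse order followed by $\xi_i^-$. For the spine of a corner, these words describe the contour read forward and backward from the corner. Each letter has a \emph{duration} $\tau$ and a \emph{displacement} $\zeta$. They are $2|T|$ and $\ell(T)$ for a tree $T$, and they are $1$ and $\xi_i^\pm$ for a number $\xi_i^\pm$. We extend both additively to words.

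Let $K$ be the least number such that every factor $I$ of either word with $\tau(I)\le2n$ satisfies
\begin{equation}\label{eqn:K}
\#I\le Kn^\eps\tau(I)^{3/4-\eps},\qquad|\zeta(I)|\le Kn^\eps\tau(I)^{1/2-\eps},
\end{equation}
where $\#I$ is the number of letters. Note that $K$ is subadditive under concatenation of sequences of vertebrae, and does not increase on passing to a factor.

\begin{lem}\label{lem:K}
All moments of $K(\Sigma_n)$ are bounded in $n$.
\end{lem}

\begin{proof}
Let $p>1/\eps$. We first claim that, under $\PP$,
\begin{equation}\label{eqn:K-free}
\EE\,K(X_1,\dots,X_h)^p\le CL\qquad\text{if }L\ge1\text{ and }h\le Ln^{3/4}.
\end{equation}
The two words are treated alike, so consider the right word of the infinite sequence. Its letters are independent. Each is the tree $T$ with probability $\nu(T)$, and a copy of $\xi^+$ with probability $\omega$. By (B1), $\EE\,\zeta=0$. Since $\nu(T)=\PP(\ff=(T))/\omega$, the upper bounds in (\ref{eqn:tails}) hold with $(\tau,|\zeta|)$ in place of $(|\ff|,\ell(\ff))$. The lower bound holds as well, by (\ref{eqn:root}).

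Let $m<4n$ be a power of $2$, and call a letter \emph{long} if $\tau>m$. The long letters cut the word into independent runs of other letters. The length $D$ of a run is geometric, with $\EE D^p\le Cm^{3p/4}$. Let $M$ be the largest absolute displacement of a factor of the run. Given $D$, the letters of the run are independent, with $|\EE\,\zeta|\le Cm^{-1/4}$. The inequalities of Doob and Rosenthal give
\[
\EE M^p\le C\,\EE\big[(Dm^{-1/4})^p+(Dm^{1/4})^{p/2}+Dm^{p/2-3/4}\big]\le Cm^{p/2}.
\]
Keep the first run and the runs that follow a long letter of $X_1,\dots,X_h$. Their expected number is at most $1+Chm^{-3/4}\le CL(n/m)^{3/4}$, and whether a run is kept depends only on earlier letters. A factor with $m/2<\tau(I)\le m$ lies in a kept run. Summing over the runs and over $m$, we bound the expectation in (\ref{eqn:K-free}) by
\[
C\sum_m\Big(\frac mn\Big)^{p\eps}L\Big(\frac nm\Big)^{3/4}\EE\Big[\frac{D^p}{m^{3p/4}}+\frac{M^p}{m^{p/2}}\Big]\le CL .
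\]
This proves the claim.

Let $K'$ and $K''$ be the values of $K$ on the two halves of $(X_1,\dots,X_h)$. The value on any cyclic shift is at most $2(K'+K'')$. If it exceeds $y\ge1$, one half has $K>y/4$, and we apply the first bound of Lemma \ref{lem:walk}(iii) to the other half. By (\ref{eqn:cycle}), (\ref{eqn:height}) and (\ref{eqn:K-free}),
\[
\PP(K(\Sigma_n)>y)\le C\delta+Cn^{3/2}\sum_{h\ge\delta n^{3/4}}h^{-3}\delta^{-1}y^{-p}\le C\delta+C\delta^{-3}y^{-p}.
\]
Take $\delta=y^{-p/4}$. Since $p$ is arbitrarily large, the result follows.
\end{proof}

\begin{pro}\label{pro:holder}
For $\alpha<\frac34$ and $\alpha'<\frac12$, all moments of the $\alpha$-H\"older norm of $H_n$ and of the $\alpha'$-H\"older norm of $Y_n$ are bounded in $n$.
\end{pro}

\begin{proof}
Let $K(t)$ be the value of $K$ on the spine of the corner $t$, and put $K(0)=K(2n)=1$. For integers $t<t'$, let $t''$ minimize $H$ on $[t,t']$. The contour from $t$ to $t''$ corresponds to a prefix of the right word of $t$, because $H$ cannot reach its running minimum strictly inside a tree of that word. Likewise, the contour from $t'$ back to $t''$ corresponds to a prefix of the left word of $t'$. Each letter changes $H$ by at most $1$. By (\ref{eqn:K}),
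\begin{align*}
|H(t')-H(t)|&\le(K(t)+K(t'))\,n^\eps(t'-t)^{3/4-\eps},\\
|Y(t')-Y(t)|&\le(K(t)+K(t'))\,n^\eps(t'-t)^{1/2-\eps}.
\end{align*}
Up to a constant factor, these bounds extend to real times if we put $K(t)=K(\lfloor t\rfloor)+K(\lceil t\rceil)$ for non-integer $t$. By Lemma \ref{lem:K}, for every $p\ge1$,
\[
\EE\int_0^1\!\!\int_0^1\Big(\frac{|H_n(t')-H_n(t)|^p}{|t'-t|^{p(3/4-\eps)}}+\frac{|Y_n(t')-Y_n(t)|^p}{|t'-t|^{p(1/2-\eps)}}\Big)\,dt\,dt'\le C.
\]
For large $p$, the Garsia--Rodemich--Rumsey inequality \cite[Appendix A]{FV} then bounds the $p$-th moments of the H\"older norms of orders $\frac34-\eps-\frac2p$ and $\frac12-\eps-\frac2p$. As $\eps$ is arbitrary, the result follows.
\end{proof}

\section{The scaling limit}\label{sec:limit}

Following an idea of Aldous \cite{Aldous}, we identify the limit of the contour through its values at independent uniform times. We proceed by induction on the number of these times.

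\subsection{Samples and marked paths}
Let $t_1,\dots,t_k$ be independent uniform corners of a nonempty tree or forest $f$. The \emph{$k$-sample} of $f$ at scale $n$ is
\[
\sigma_k(f)=\Big(\frac{\ell(f)}{b_n},\frac{|f|}{n};\ \mathbf z_1,\dots,\mathbf z_k\Big)\in\RR^{2+3k},\qquad
\mathbf z_i=\Big(\frac{t_i}{2n},\frac{H(t_i)}{a_n},\frac{Y(t_i)}{b_n}\Big).
\]
We \emph{mark} a sequence of vertebrae by attaching to each nonempty forest its $k$-sample, independently given the forests.

A \emph{marked path} of duration $R$ is a c\`adl\`ag path $(\bS^\pm,\bN^\pm)$ on $[0,R]$, started at $0$, such that $\bN^\pm$ is the sum of its positive jumps and $\bN_R>0$. Each jump $(x,m)$ of $(\bS^-,\bN^-)$ or $(\bS^+,\bN^+)$ carries a mark $(x,m;\mathbf z_1,\dots,\mathbf z_k)$. Marked sequences of $h$ vertebrae \emph{converge} to a marked path if $h/a_n\to R$, the walks rescaled as in Lemma \ref{lem:walk}(i) converge in the Skorokhod sense, and for each jump of the limit the marks of the corresponding forests converge. This convergence comes from a separable metric, and we use Skorokhod's representation theorem without further mention.

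A marked path defines a random element of $\RR^{2+3(k+1)}$, called its \emph{glued sample}. The first two coordinates are $(\bS_R,\bN_R)$, and the first point is $\mathbf z=(\bN_R^-,R,\bS_R^-)$. For $i=1,\dots,k$, choose independently a jump with probability proportional to its coordinate $m$. Let $r$ be its time, and let $\mathbf z_i$ be the $i$-th point of its mark. The $(i+1)$-st point is
\begin{equation}\label{eqn:glue}
\mathbf z+\mathbf z_i-(\bN_r^-,\,r,\,\bS_r^-)\qquad\text{or}\qquad\mathbf z+\mathbf z_i+(\bN_{r-}^+,\,-r,\,\bS_{r-}^+),
\end{equation}
according as the jump is on the side $-$ or $+$.

\begin{lem}\label{lem:glue}
Suppose that the marked spines of a sequence of pairs $(T,t)$ converge to a marked path. Form a $(k+1)$-sample of $T$ from $t$ and $k$ uniform corners, where the $i$-th of these is replaced by the $i$-th marked corner of a forest whenever it is a corner of that forest. Then this sample converges in distribution to the glued sample.
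\end{lem}

\begin{proof}
The first point converges by (\ref{eqn:position}). The forests $f_j^-$ and $f_j^+$ begin at height $h-j+1$. They begin at the times $t-2N_j^-+1$ and $t+2N_{j-1}^+$, and at the ordinates $Y(t)-S_j^-+\xi_j^-$ and $Y(t)+S_{j-1}^+$, respectively. If $f_j^-$ corresponds to a jump of the limit, then $\xi_j^-=o(b_n)$, since the jump and the label in the mark have the same limit. This gives (\ref{eqn:glue}) for each jump. Since $\bN$ is the sum of its jumps, finitely many such forests contain all but an arbitrarily small fraction of the corners.
\end{proof}

When the marks are random as above, the replacement in Lemma \ref{lem:glue} leaves the $k$ corners independent and uniform.

We shall use some standard properties of $\bS$. They follow from the regularity of $0$ for both half-lines, duality and the compensation formula (see \cite[Chapters VI--VIII]{Bertoin}).
\begin{enumerate}[label=(M)]
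\item Almost surely, on each interval with rational endpoints, the infimum of $\bS$ is attained at a unique time, which is interior and is not a jump time. Moreover, $\bS$ takes values below $\bS_{r-}$ in every left neighborhood of every jump time $r$.
\end{enumerate}

\begin{pro}\label{pro:samples}
For each $k\ge0$, there is a measure $\Pi_k$ on $\RR^{2+3k}$, not depending on the model, such that $a_n\PP(\sigma_k(\ff)\in\cdot\,)\Rightarrow\Pi_k$.
\end{pro}

\begin{proof}
For $k=0$, this is (B3). Suppose that the assertion holds for $k$. In the proof of Lemma \ref{lem:walk}(i), the large forests together with their marks then converge to two Poisson processes of intensity $dr\otimes\Pi_k$. So on bounded intervals the marked sequence $X_1,X_2,\dots$ converges in distribution to the marked path built from them, which we call the \emph{marked L\'evy path}.

Let $\mathbf e$ be an independent exponential variable of mean $1$. Let $\kappa$ be the first index with $N_\kappa>n\mathbf e$, and let $\gamma$ be the last index at which $S_0,\dots,S_{\kappa-1}$ is minimal. The probability that $(X_1,\dots,X_{\kappa-1})$ equals a given sequence of length $i$ is proportional to its $\PP$-probability times $e^{-N_i/n}$. This weight is multiplicative. Every sequence factors uniquely into a sequence along which $S$ ends at its minimum, followed by a spine or by nothing. By (\ref{eqn:spine}), the sequence $(X_{\gamma+1},\dots,X_{\kappa-1})$ is therefore the spine of $(T,t)$ with probability $\nu(T)e^{-|T|/n}/Z_n$, where $Z_n$ is a normalizing constant.

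Almost surely, $\bN$ jumps strictly across $\mathbf e$. By (M), the infimum of $\bS$ before that jump is attained at a unique, strictly earlier time, at which $\bS$ is continuous. Hence $(X_{\gamma+1},\dots,X_{\kappa-1})$ converges to the part of the marked L\'evy path strictly between these two times. Let $\mathbb M$ be the law of its glued sample. It is carried by $\{m>0\}$ and does not depend on the model. By Lemma \ref{lem:glue}, for every bounded continuous $G$,
\begin{equation}\label{eqn:meander}
\frac1{Z_n}\sum_T(2|T|-1)\,e^{-|T|/n}\,\nu(T)\,\EE\,G(\sigma_{k+1}(T))\longrightarrow\int G\,d\mathbb M .
\end{equation}

We now compare trees and forests by (\ref{eqn:root}). Conditionally on $|\ff|>\eps n$, the tree $(\xi,\ff)$ is positive with probability tending to $1$, because $\Pi$ does not charge $\{x=0\}$. Its samples can be coupled with those of $\ff$ so that the difference tends to $0$ in probability. In particular, $a_n\nu(\sigma_0\in\cdot\,)\Rightarrow\omega\Pi$. Take for $G$ in (\ref{eqn:meander}) the continuous functions of $m$ with compact support in $(0,\infty)$. It follows that
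\[
a_nZ_n/n\to\omega c_0,\qquad\text{where }c_0=\int2me^{-m}\,d\Pi .
\]
Set $\Pi_{k+1}=c_0\,\frac{e^m}{2m}\,\mathbb M$. By (\ref{eqn:meander}), $a_n\nu(\sigma_{k+1}\in\cdot\,)$ converges to $\omega\Pi_{k+1}$ against bounded continuous functions supported in $\{\eps\le m\le1/\eps\}$. Its mass on $\{m>1/\eps\}$ is $O(\eps^{3/4})$, and the $m$-marginal of $\Pi$ has no atoms. Thus $a_n\nu(\sigma_{k+1}\in\cdot\,)\Rightarrow\omega\Pi_{k+1}$. The same comparison transfers this back to forests, and the result follows by induction.
\end{proof}

\subsection{A proof of Theorems \ref{thm:invariance} and \ref{thm:curve}}
Fix $k$. If $p_R(0,1)>0$, the \emph{bridge of duration $R$} is the marked L\'evy path conditioned on $(\bS_R,\bN_R)=(0,1)$. That is, for each $r<R$, its restriction to $[0,r]$ has density
\begin{equation}\label{eqn:bridge}
p_{R-r}(-\bS_r,1-\bN_r)/p_R(0,1)
\end{equation}
with respect to the marked L\'evy path. The following result is an analogue of Vervaat's construction of the Brownian excursion \cite{Vervaat}.

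\begin{pro}\label{pro:bridge}
The marked spine $\Sigma_n$ converges in distribution to the marked path obtained as follows. Choose $R$ with density proportional to $p_R(0,1)/R$, take the bridge of duration $R$, and shift it cyclically so that it starts at the minimum of $\bS$.
\end{pro}

\begin{proof}
Let $h/a_n\to R$ with $p_R(0,1)>0$, and condition $(X_1,\dots,X_h)$ on $(S_h,N_h)=(1,n)$. By the Markov property and Lemma \ref{lem:walk}(ii), its first $\lfloor a_nr\rfloor$ marked vertebrae converge to the law with density (\ref{eqn:bridge}), for each $r<R$. The conditioned sequence is exchangeable, so the same holds for every cyclic arc of length $r$. Applying this to $[0,2R/3]$ and $[R/3,R]$ gives tightness on $[0,R]$, with no jump at $R$. Hence the whole sequence converges to the bridge.

On each fixed arc of length less than $R$, the increments of the bridge are absolutely continuous with respect to those of the L\'evy path. Any two times lie inside one of countably many such arcs. So $\bN$ is the sum of its jumps, and by (M) the minimum of $\bS$ is attained at a unique time, which is not a jump time. It follows that $\rot(X_1,\dots,X_h)$ converges to the shifted bridge.

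Multiply the sum in (\ref{eqn:cycle}) by $nb_n$, and view it as an integral in $R=h/a_n$. By Lemma \ref{lem:walk}, $nb_n\PP(S_h=1,N_h=n)$ tends to $p_R(0,1)$ and is at most $C\min(R,R^{-2})$. Dominated convergence thus applies to every bounded continuous $G$. For $G=1$ it gives
\[
nb_n(2n-1)\nu(n,1)\longrightarrow\int_0^\infty p_R(0,1)\,\frac{dR}{R},
\]
and this limit is positive by (B2). The result follows on taking the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
By Proposition \ref{pro:holder}, the pairs $(H_n,Y_n)$ are tight, and every subsequential limit has the stated regularity. By Proposition \ref{pro:bridge} and Lemma \ref{lem:glue}, for every $k$ the sample $\sigma_k(T_n)$ converges to a law that does not depend on the model. So for any subsequential limit $(\bH,\bY)$ and independent uniform times $U_i$, the law of the sequence $(U_i,\bH(U_i),\bY(U_i))_{i\ge1}$ is the same. The times $U_i$ are dense, so this sequence determines the continuous curve. Hence the limit is unique.

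Choose $\alpha<\frac34$ and $\alpha'<\frac12$ with $\alpha+\alpha'>1$. By Young's theorem \cite[Chapter 6]{FV}, $|\int H_n\,dY_n|$ is at most a constant times the product of the corresponding H\"older norms. Moreover, the integral is continuous for uniform convergence on sets where these norms are bounded. The assertions on the area now follow from (\ref{eqn:green}) and Proposition \ref{pro:holder}.
\end{proof}

Theorem \ref{thm:curve} follows from Theorem \ref{thm:invariance}, Lemma \ref{lem:fish-critical} and Proposition \ref{pro:blocks}(i).

\subsection{A proof of Theorem \ref{thm:metric}}

\begin{lem}\label{lem:small-mass}
For every $\beta<\frac43$, the limit in Proposition \ref{pro:bridge} satisfies $\bN_r=O(r^\beta)$ as $r\to0$, almost surely.
\end{lem}

\begin{proof}
By the absolute continuity on arcs, it suffices to prove this for the increments of the L\'evy process after the time of its minimum on a rational interval. That time starts an excursion of $\bS$ above its running infimum, computed from the left end of the interval. Let $\mathbf n$ be the It\^o measure of these excursions, with the negative of the infimum as local time. Each excursion carries the increments of $\bN$, and we put $\bS=0$ after its end.

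The first excursion of length more than $1$ is independent of its starting time, which is at most $1$ with positive probability. Hence
\[
\mathbf n\big(\bS_1\bN_1^{1/10}\big)\le C\,\EE\Big[\bN_2^{1/10}\sup_{[0,2]}|\bS|\Big]<\infty,
\]
by H\"older's inequality with exponents $5$ and $\frac54$. After time $r$, an excursion is a nonnegative martingale. For $y>0$, the maximal inequality and scaling give
\[
y\,\mathbf n\Big(\bN_r>r^\beta,\ \sup_{[r,\infty)}\bS>y\Big)\le\mathbf n(\bS_r;\,\bN_r>r^\beta)=\mathbf n(\bS_1;\,\bN_1>r^{\beta-4/3})\le Cr^{(4/3-\beta)/10}.
\]
Apply the Borel--Cantelli lemma along $r=2^{-i}$, and let $y\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Every label is a difference of two values of $Y$, so the largest label of $T_n$ is $O(n^{1/2})$ in probability. By Proposition \ref{pro:blocks}(iii), $F_n$ and $T_n$ have the same limit at scale $n^{3/4}$. The tree coded by a function depends continuously on that function \cite[Section 2]{LeGall}, so this limit is $\T$.

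The projection $[0,1]\to\T$ is H\"older continuous of every order less than $\frac34$. Hence $\dim\T\le\frac43$. For the lower bound, pass to a subsequence along which $H_n$, the rescaled uniform corner and its spine converge jointly. Let $U$ be the limit of the corner, which is uniform and independent of $\bH$. The nodes at distance less than $k$ from $v_1$ lie in the subtree of $v_k$, whose contour has duration $2N_k$. By Fatou's lemma, for all $r<R$,
\[
\mathrm{Leb}\{t: d_{\bH}(t,U)<r\}\le\bN_r .
\]
By Lemma \ref{lem:small-mass}, the image of Lebesgue measure on $\T$ gives mass $O(r^\beta)$ to the ball of radius $r$ around almost every point, for each $\beta<\frac43$. The mass distribution principle gives $\dim\T\ge\frac43$.
\end{proof}

\section{The area of fighting fish}\label{sec:area}

The convergence in Theorem \ref{thm:area} is contained in Theorem \ref{thm:invariance} and Proposition \ref{pro:blocks}(ii). In this section, we extract the moments from (\ref{eqn:functional}) one at a time, as is classically done for the Airy law \cite{FL,Richard}. Since they are already known to converge, real asymptotics in $z$ are enough.

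\begin{lem}\label{lem:pumping}
Let $k\ge1$. As $\eps=1-27z/4$ decreases to $0$,
\[
A_k-\tfrac32\mathbf 1_{k=1}=\big(-9\sqrt3\;972^{-k/4}e_k+o(1)\big)\,\eps^{3/2-5k/4}.
\]
\end{lem}

\begin{proof}
For $0<z<\frac4{27}$, each $W_k$ is analytic in $|u|<\frac13$, because $\nu$ is finite and $\area(T)\le|T|^2$. Put $\Omega=W-W_0$, and recall that $V(V+2J)=z(1+u)^2/u$. Subtracting from (\ref{eqn:functional}) its value at $\theta=0$ gives
\begin{equation}\label{eqn:expanded}
W(ue^{-\theta})-W(u)+z(A-A_0)=\frac{2J}{V}\,\Omega+(V+2J)\sum_{i\ge2}\Big(\frac\Omega V\Big)^i .
\end{equation}
Make the substitutions
\[
s=\frac{1-\delta}3,\qquad u=se^{-3\delta x},\qquad\theta=\frac{9\sqrt3}4\,\delta^{5/2}\lambda,\qquad\rho=\frac2{\sqrt3}\,\delta^{3/2}.
\]
Here $\lambda$ is a formal variable and $x$ is complex with $|x|<\frac13$, so that $|u|<\frac13$. All limits below are for $\delta\to0$, coefficientwise in $\lambda$ and locally uniformly in $x$. Define
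\begin{align*}
\hat w&=\sum_{k\ge0}\hat w_k(x)\lambda^k=\frac{J+\Omega}{\rho},\\
\hat e&=\sum_{k\ge1}\hat e_k\lambda^k=\frac{2}{3\delta^3}\Big(\frac29\theta-z(A-A_0)\Big).
\end{align*}
By (\ref{eqn:V}), we have $V\to\frac89$, $\hat w_0\to w_0$ and $\hat w_0(0)=0$.

Up to a term independent of $u$, we have $W=\rho\hat w-z/(2u)$. Replacing $u$ by $ue^{-\theta}$ shifts $x$ by $\frac98\rho\lambda$. Moreover, $\frac z{2u}(e^\theta-1)=\frac29\theta+O(\delta^{7/2})$. Dividing (\ref{eqn:expanded}) by $\frac98\rho^2=\frac32\delta^3$, we obtain
\begin{multline*}
\frac{\hat w(x+\frac98\rho\lambda)-\hat w(x)}{\frac98\rho}-\hat e+o(1)\\
=\frac{16}{9V}\,\hat w_0(\hat w-\hat w_0)+\frac{8(V+2J)}{9V^2}\sum_{i\ge2}\Big(\frac\rho V\Big)^{i-2}(\hat w-\hat w_0)^i .
\end{multline*}
Suppose that $\hat w_i\to w_i$ for all $i<k$. Their derivatives then converge too, and the coefficient of $\lambda^k$ gives
\[
\frac{16}{9V}\,\hat w_0\hat w_k+\hat e_k\longrightarrow w_{k-1}'-\sum_{i=1}^{k-1}w_iw_{k-i}.
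\]
At $x=0$, this shows $\hat e_k\to e_k$. It then shows $\hat w_k\to w_k$ on circles around $0$, and hence inside them by the maximum principle. By induction, $\hat e_k\to e_k$ for all $k$.

Finally, $\eps\sim\frac34\delta^2$. Thus $\theta/\lambda\sim972^{1/4}\eps^{5/4}$, $\frac{3\delta^3}{2z}\sim9\sqrt3\,\eps^{3/2}$ and $\frac2{9z}=\frac32+O(\eps)$. The result follows from the definition of $\hat e$.
\end{proof}

\begin{lem}\label{lem:growth}
We have $|e_k|\le C^kk!$ for all $k\ge1$.
\end{lem}

\begin{proof}
For an analytic function $\varphi$ on the unit disc, let
\[
\|\varphi\|_k=\sup_{1/4\le r<1/2}(\tfrac12-r)^k\max_{|x|\le r}|\varphi(x)| .
\]
Then $\|\varphi\tilde\varphi\|_{i+j}\le\|\varphi\|_i\|\tilde\varphi\|_j$. Cauchy's estimate with radius $(\frac12-r)/(k+1)$ gives $\|\varphi'\|_k\le3k\|\varphi\|_{k-1}$. Let $\varphi_k$ be the right side of (\ref{eqn:recursion}). Since $|w_0|\ge\frac16$ for $\frac14\le|x|\le\frac12$, we have $\|w_k\|_k\le6\|\varphi_k\|_k$ and $|e_k|\le4^k\|\varphi_k\|_k$. The numbers $y_k=\|w_k\|_k/k!$ therefore satisfy
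\[
y_k\le6\,\frac{\|\varphi_k\|_k}{k!}\le18y_{k-1}+6\sum_{i=1}^{k-1}y_iy_{k-i}.
\]
This recursion of Catalan type allows at most exponential growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
We have $k!A_k=\sum_n|\F_n|\,\EE[\area(F_n)^k]\,z^n$, and $\EE[\area(F_n)^k]=(\EE[\bA^k]+o(1))n^{5k/4}$. By (\ref{eqn:count}) and the Abelian theorem for power series, for $k\ge2$,
\[
k!A_k=\Big(\frac{\sqrt3}{2\sqrt\pi}\,\Gamma\Big(\frac{5k}4-\frac32\Big)\EE[\bA^k]+o(1)\Big)\eps^{3/2-5k/4}.
\]
For $k=1$, the series converges at $z=\frac4{27}$, and the same estimate holds for $A_1(z)-A_1(\frac4{27})$. Comparison with Lemma \ref{lem:pumping} gives (\ref{eqn:moments}). By Lemma \ref{lem:growth}, $\EE[\bA^k]\le C^k(k!)^{3/4}$. So $\bA$ has finite exponential moments, and its moments determine its law.
\end{proof}

\section{Tamari intervals}\label{sec:tamari}

In this section, we show that Tamari intervals form a second critical model, and we compare their two paths.

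\subsection{A tree structure on Tamari intervals}
We recall the decomposition of \cite{Chapoton,BFP}, in the form given in \cite[Section 3.2]{DH-B}. Every interval is uniquely a concatenation of intervals with prime upper paths. The latter are exactly the pairs
\begin{equation}\label{eqn:tamari}
[\,\mathsf UP'\mathsf DP'',\ \mathsf UQ\mathsf D\,],
\end{equation}
where $P',P''$ are Dyck paths and $[P'P'',Q]$ is an interval, possibly empty. By a result of Pons \cite{Pons} (see also \cite[Section 3.2]{DH-B}), the statistic $\chain$ is additive under concatenation, and its value on (\ref{eqn:tamari}) is $\chain(P'P'',Q)$ plus the number of prime factors of $P''$.

Represent (\ref{eqn:tamari}) by a node whose subtrees represent the factors of $[P'P'',Q]$. If $P'$ has $g$ prime factors, decorate the node by $\xi=(2-g,-1)$. Then $\eta=1-g$, and the label of a node is the number of prime factors of its lower path. The constraint on $g$ is exactly that this label be positive. Thus the intervals of size $n$ correspond to the forests of $n$ nodes with such decorations. Adding a root of label $1$ replaces $[P,Q]$ by $[\mathsf UP\mathsf D,\mathsf UQ\mathsf D]$, and gives a bijection onto the corresponding positive trees $T$ with $n+1$ nodes and root label $1$. Under this bijection,
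\begin{equation}\label{eqn:dictionary}
H=\mathsf UQ\mathsf D,\qquad\chain(P,Q)=\area(T)-n-1 .
\end{equation}

\begin{lem}\label{lem:tamari-critical}
Let $\omega=\frac34$ and $\xi=(2-g,-1)$, where $\PP(g=i)=\frac14(\frac34)^i$ for $i\ge0$. This is a critical model with $a=2^{-3/4}$ and $b=2^{3/2}$, and $T_{n+1}$ is the tree of a uniform interval of size $n$.
\end{lem}

\begin{proof}
We have $\nu(T)=z^{|T|}(4/3)^{\ell(T)}$ with $z=27/256$, so $T_{n+1}$ is uniform. The series $\Phi(u)=\sum_fz^{|f|}u^{\ell(f)}$ over forests satisfies
\[
1-\frac1{\Phi(u)}=zu\,\frac{u\Phi(u)-\Phi(1)}{u-1},
\]
and $\Phi(1)=32/27$ by \cite[Theorem 10]{BFP}. Solving the quadratic equation gives
\[
\Phi(u)=\frac{9u/8-1+(1-3u/4)^{3/2}}{2zu^2}.
\]
At $u=\frac43$ we have $\Phi=1/\omega$ and $\EE\,\ell(\ff)=u\Phi'/\Phi=1$. Since $\EE g=3$, this proves (B1).

By \cite[Section 3]{BFP}, the number of intervals of size $m$ whose lower path has $j$ prime factors is
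\[
\frac{j\,(4m-2j-1)!}{(3m-j+1)!\,(m-j)!}\binom{2j+2}{j+1}.
\]
Therefore
\[
\PP(|\ff|=m,\ell(\ff)=j)=\frac34\cdot\frac{j\,4^{-j}\binom{2j+2}{j+1}}{(4m-2j)(3m-j+1)}\,\PP\big(\Bin(4m-2j,\tfrac14)=m-j\big).
\]
This is at most $Cj^{1/2}m^{-5/2}e^{-cj^2/m}$. It is equivalent to $\frac{\sqrt6}{12\pi}j^{1/2}m^{-5/2}e^{-j^2/(6m)}$, uniformly for $j/\sqrt m$ in compact subsets of $(0,\infty)$. These estimates give the upper bound in (B2), and (B3) with the stated constants. The lower bound in (B2) follows from Chapoton's formula.
\end{proof}

\subsection{A proof of Theorem \ref{thm:tamari}}
In both paths of the interval of a tree, the $i$-th up step is created by the $i$-th node $v$ in depth-first order. In the upper path it ends at height $d(v)$. Let $d'(v)$ be the height at which it ends in the lower path.

\begin{lem}\label{lem:third}
With probability tending to $1$, every node $v$ of $T_n$ satisfies $|3d'(v)-d(v)|\le2\sqrt n\log n$.
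\end{lem}

\begin{proof}
Take the spine of the corner just after the entrance into $v$, so that $v_1=v$ and $h=d(v)$. Write $\xi_k^-=2-g_k$. In the lower path of the subtree at $v_k$, let $q_k$ be the number of prime factors before the one containing the up step of $v$. Then $q_1=0$. When (\ref{eqn:tamari}) is applied at $v_k$ with $k\ge2$, this step lies in $P'$ if and only if $g_k>q_{k-1}+\ell(f_k^-)$. In that case its height increases by $1$, and otherwise its height is unchanged. Hence
\[
q_k=\max\big(q_{k-1}+\ell(f_k^-)+1-g_k,\ 0\big),\qquad d'(v)=\#\{k\le h: q_k=0\}.
\]
For $k\ge2$ with $q_k=0$, call $g_k-1-q_{k-1}-\ell(f_k^-)\ge0$ an \emph{overshoot}. There are $d'(v)-1$ of them. The sequence $q$ is the walk with the increments of $S_k^--k$, reflected at $0$. So the overshoots add up to
\[
(S_1^--1)-\min_{1\le k\le h}(S_k^--k).
\]
Each $S_k^-$ is a difference of two values of $Y$. Thus this sum differs from $d(v)-1$ by at most $4\max|Y|$.

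The same recursion defines overshoots for any sequence of vertebrae. Call a sequence \emph{bad} if, for some $i\le n$, the sum of its first $i$ overshoots differs from $3i$ by more than $\sqrt n\log n$. Under $\PP$, the successive overshoots are independent copies of $g$, since the geometric law has no memory. By Chernoff's bound, a sequence is bad with probability at most $2ne^{-c\log^2n}$. By (\ref{eqn:spine}), the expected number of corners of $T_n$ with a bad spine is at most $2n^2e^{-c\log^2n}/\nu(n,1)$, which tends to $0$. If there is no such corner, then
\[
|3d'(v)-d(v)|\le\sqrt n\log n+4\max|Y|+2
\]
for all $v$. The result follows since $\max|Y|/\sqrt n$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tamari}]
The joint convergence of the last two coordinates follows from Theorem \ref{thm:invariance}, Lemma \ref{lem:tamari-critical} and (\ref{eqn:dictionary}), as $ab=2^{3/4}$.

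If the $i$-th up step of a Dyck path ends at height $d_i$, then it ends at time $2i-d_i$. Until the next up step ends, the path stays between $d_{i+1}-1$ and $d_i+1$. After the last up step it descends to $0$. All heights in $P_n$ and $Q_n$ are $o(n)$ in probability. So either rescaled path converges uniformly to a continuous function vanishing at $1$ if and only if its rescaled sequence $(d_i)$ does. Lemma \ref{lem:third} now gives $\max|3P_n-Q_n|=o(n^{3/4})$ in probability, and the theorem follows.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{thm:tamari} transfers information in both directions. Combined with Chapuy's limit law \cite[Theorem 1.1]{Chapuy}, it shows that the abscissa of a uniform boundary point of the limiting fish has the moments
\[
\EE[\bH(U)^k]=\Big(\frac{16}{27}\Big)^{k/4}\frac{\Gamma(1+3k/4)}{\Gamma(1+k/2)}.
\]
Under the bijection of Bernardi and Bonichon \cite{BB}, the lower path of an interval is the contour of one tree of the minimal Schnyder wood of a triangulation. For a uniform simple triangulation with $n$ inner vertices, this tree rescaled by $n^{3/4}$ therefore converges to $\frac13 2^{-3/4}\,\T$.

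We expect $\T$ to be a multiple of the Brownian growth-fragmentation tree of \cite{BCR,CC}, started from label $0$ and conditioned to have unit mass. We have not proved this identification. It would also be interesting to verify (B1)--(B3) for general decoration laws. This would make (\ref{eqn:moments}) the area law of a large class of equations with one catalytic variable.

\begin{thebibliography}{99}
\bibitem{Aldous} D. Aldous, The continuum random tree III, Ann. Probab. 21 (1993), 248--289.
\bibitem{BD} C.M. Bender, G.V. Dunne, Large-order perturbation theory for a non-Hermitian PT-symmetric Hamiltonian, J. Math. Phys. 40 (1999), 4616--4621.
\bibitem{BB} O. Bernardi, N. Bonichon, Intervals in Catalan lattices and realizers of triangulations, J. Combin. Theory Ser. A 116 (2009), 55--75.
\bibitem{Bertoin} J. Bertoin, L\'evy Processes, Cambridge University Press, 1996.
\bibitem{BCR} J. Bertoin, N. Curien, A. Riera, Self-similar Markov trees and scaling limits, arXiv:2407.07888.
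\bibitem{BFP} M. Bousquet-M\'elou, \'E. Fusy, L.-F. Pr\'eville-Ratelle, The number of intervals in the $m$-Tamari lattices, Electron. J. Combin. 18(2) (2011), P31.
\bibitem{Chapoton} F. Chapoton, Sur le nombre d'intervalles dans les treillis de Tamari, S\'em. Lothar. Combin. 55 (2006), B55f.
\bibitem{Chapuy} G. Chapuy, On the scaling of random Tamari intervals and Schnyder woods of random triangulations (with an asymptotic D-finite trick), arXiv:2403.18719.
\bibitem{Chen} L. Chen, Enumeration of fully parked trees, arXiv:2103.15770.
\bibitem{CC} A. Contat, N. Curien, Universality for catalytic equations and fully parked trees, arXiv:2503.17348.
\bibitem{DGRS-A} E. Duchi, V. Guerrini, S. Rinaldi, G. Schaeffer, Fighting fish, J. Phys. A 50 (2017), 024002.
\bibitem{DGRS-B} E. Duchi, V. Guerrini, S. Rinaldi, G. Schaeffer, Fighting fish: enumerative properties, S\'em. Lothar. Combin. 78B (2017), Art. 43; arXiv:1611.04625.
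\bibitem{DH-A} E. Duchi, C. Henriet, A bijection between non-separable planar maps and fighting fish, Electron. J. Combin. 33(2) (2026), P2.22.
\bibitem{DH-B} E. Duchi, C. Henriet, A bijection between Tamari intervals and extended fighting fish, arXiv:2206.04375.
\bibitem{EFP} S.-P. Eu, T.-S. Fu, Y.-R. Pan, On ternary trees and fighting fish, arXiv:2509.16667.
\bibitem{Fang} W. Fang, Fighting fish and two-stack sortable permutations, S\'em. Lothar. Combin. 80B (2018).
\bibitem{FL} P. Flajolet, G. Louchard, Analytic variations on the Airy distribution, Algorithmica 31 (2001), 361--377.
\bibitem{FV} P.K. Friz, N.B. Victoir, Multidimensional Stochastic Processes as Rough Paths, Cambridge University Press, 2010.
\bibitem{LeGall} J.-F. Le Gall, Random trees and applications, Probab. Surv. 2 (2005), 245--311.
\bibitem{Pons} V. Pons, The Rise-Contact involution on Tamari intervals, Electron. J. Combin. 26(2) (2019), P2.32.
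\bibitem{Raney} G.N. Raney, Functional composition patterns and power series reversion, Trans. Amer. Math. Soc. 94 (1960), 441--451.
\bibitem{Richard} C. Richard, Limit distributions and scaling functions, in: Polygons, Polyominoes and Polycubes, Lecture Notes in Phys. 775, Springer, 2009, 247--299.
\bibitem{Vervaat} W. Vervaat, A relation between Brownian bridge and Brownian excursion, Ann. Probab. 7 (1979), 143--149.
\end{thebibliography}

\end{document}
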